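\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title{Symplectic rigidity of Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler manifold which is symplectically deformation equivalent to an irreducible Hermitian symmetric space of compact type is biholomorphic to that space. This applies in particular to every Grassmannian. The only symplectic data needed are the cohomology ring, the Chern classes and the Gromov-Witten invariants of degree one.
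\end{abstract}

\maketitle

\section{Introduction}

Two compact K\"ahler manifolds $(X,\omega)$ and $(X',\omega')$ are \emph{symplectically deformation equivalent} if there is a diffeomorphism $\varphi:X\to X'$ such that $\omega$ and $\varphi^*\omega'$ are joined by a path of symplectic forms. A basic problem is to decide how much of the complex geometry survives this equivalence. Uniruledness does, by the work of Koll\'ar \cite{Ko98} and Ruan \cite{Ru}. Starr \cite{St} showed that $X$ is rationally connected if $X'$ is a rational homogeneous space, and Wu \cite{Wu} recently obtained the same conclusion for any Fano manifold $X'$. For a Grassmannian, one can ask for much more, namely whether the symplectic structure determines the complex structure. We answer this question for all irreducible compact Hermitian symmetric spaces.

\bigskip

\noindent\textbf{Main Theorem.} {\itshape Let $S$ be an irreducible Hermitian symmetric space of compact type. Every compact K\"ahler manifold that is symplectically deformation equivalent to $S$ is biholomorphic to $S$.}

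\bigskip

\noindent For projective spaces and quadrics, this goes back to Hirzebruch-Kodaira \cite{HK}, Brieskorn \cite{Br} and Kobayashi-Ochiai \cite{KO}. The classifications of Fujita \cite{Fu90} and Mukai \cite{Mu} cover four more spaces: $Gr(2,5)$, $Gr(2,6)$, $LG(3,6)$ and the spinor tenfold. We do not know of any other case in the literature. The closest general result is the theorem of Hwang and Mok \cite{HM98} that $S$ is rigid under K\"ahler deformation. Since the fibers of a K\"ahler family are symplectically deformation equivalent, our theorem extends theirs to the situation where no holomorphic family is given. Here is a more detailed statement.

\begin{thm}\label{thmgeneral}
Let $S$ be as above, and let $X$ be a compact K\"ahler manifold. The following are equivalent.
\begin{enumerate}
\item $X$ is biholomorphic to $S$.
\item $X$ is symplectically deformation equivalent to $S$.
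\item $X$ is Fano, and there is an isomorphism of graded rings $H^*(S,\ZZ)\cong H^*(X,\ZZ)$ preserving the Chern classes and the genus zero, degree one Gromov-Witten invariants $\langle \mathrm{pt},\gamma_1,\dots,\gamma_r\rangle_1$.
\end{enumerate}
\end{thm}

The invariants in (3) are intersection numbers on the space $M$ of lines through a general point of $X$. By a theorem of Mok \cite{Mok}, we can recognize $X$ once we know the tangent directions of these lines. In a holomorphic family, $M$ is a deformation of its counterpart for $S$. In our situation only characteristic numbers of $M$ are available, and even its connectedness is unclear. The next example shows the difficulty.

\begin{example}
Let $S=Gr(2,5)$. The lines through a point of $S$ are parametrized by $\PP^1\times\PP^2$. If $X$ satisfies (3), then $M$ is a smooth threefold with an ample class $\psi$ and a divisor class $D$ such that
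$$K_M\equiv D-3\psi,\quad \psi^3=3,\quad D\psi^2=1,\quad D^2\psi=D^3=0,\quad \chi(\OO_M)=1.$$
All these identities also hold for the disjoint union of a quadric threefold, with $D=0$, and a scroll of degree one over an elliptic curve, with $D$ a fiber. This union is excluded by its Euler number, which is $4$ instead of $6$.
\end{example}

The hardest case is $S=Gr(k,n)$ with $n$ slightly larger than $2k$. There we use that a Segre variety with unequal factors has a small dual variety, a property which Chern numbers can detect. For embedded manifolds, its consequences were worked out by Ein \cite{Ein} and Beltrametti-Fania-Sommese \cite{BFS}; see \cite{LPS} for discriminants of ample and spanned line bundles. The tangent map of $M$ is not known to be an immersion, however. Our main technical result, Proposition \ref{propdegree}, is a substitute for Ein's theorem that allows ramification. Its proof combines the symplectic form of $T^*X$, used in the manner of \cite{CMSB}, with A'Campo's theorem on monodromy.

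Irreducibility cannot be dropped, because $\PP^1\times\PP^1$ deforms to the Hirzebruch surface $\mathbb{F}_2$. Nor does the theorem hold for every $G/P$ of Picard number one, because the orthogonal Grassmannian $OG(2,7)$ has a smooth non-homogeneous specialization \cite{PP}.

Section 2 collects what we need about lines and states the algebraic form of our result. Section 3 treats Grassmannians. Section 4 treats the other spaces and completes the proof of Theorem \ref{thmgeneral}, with the details for spinor varieties deferred to section 5.

\section{Main results}

\subsection{Notations}\label{subsecnot}
We work over $\CC$. We write $\equiv$ for numerical equivalence, and $\PP(V)$ for the space of one-dimensional subspaces of $V$. On a polarized variety, a \emph{line} is an irreducible rational curve of degree one. The variety is \emph{conic-connected} if two general points lie on an irreducible rational curve of degree at most two. Our references for rational curves are \cite{Ko96} and \cite{Hw}.

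Let $X$ be a Fano manifold of dimension $N$ with $\mathrm{Pic}(X)=\ZZ H$, where $H$ is ample and $-K_X=(p+2)H$. Fix a general point $x\in X$, and let $M$ be the fiber over $x$ of the evaluation map $\overline{M}_{0,1}(X,1)\to X$. Every line through $x$ is free. Hence $M$, if nonempty, is smooth and projective of pure dimension $p$. Let
$$\pi:U\to M,\qquad \sigma\subset U,\qquad e:U\to X$$
be the universal $\PP^1$-bundle, its marked section and the evaluation map.

By Theorems 3.3 and 3.4 of \cite{Ke}, every line through $x$ is smooth at $x$, and taking tangent directions defines a finite morphism
$$\tau:M\to\PP(T_xX).$$
Thus $e^{-1}(x)=\sigma$ as schemes. The line bundle $\psi:=\tau^*\OO(1)=\OO(-\sigma)|_\sigma$ is ample and spanned. Restricting to $\sigma$ and to a fiber of $\pi$, we see that
\begin{equation}\label{eqH}
e^*H=\sigma+\pi^*\psi.
\end{equation}
In particular, $e$ contracts no curve outside $\sigma$.

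For $\gamma\in H^*(X)$, we put $T(\gamma):=\pi_*e^*\gamma$. If $\gamma$ has positive degree, then $e^*\gamma$ vanishes on $\sigma$, so that $e^*\gamma=e^*H\cdot\pi^*T(\gamma)$. It follows that $T(H)=1$ and $T(H\gamma)=\psi T(\gamma)$. The next lemma is well known (see \cite{AC} for (2), and \cite{St} for symplectic applications of such formulas).

\begin{lemma}\label{lemtaut}
\begin{enumerate}
\item $\langle\mathrm{pt},\gamma_1,\dots,\gamma_r\rangle_1=\int_M T(\gamma_1)\cdots T(\gamma_r)$.
\item $\ch_j(T_M)=T(\theta_j)$, where $\theta_j$ is a linear combination of the classes $H^i\ch_{j+1-i}(T_X)$ with rational coefficients depending only on $N$, $i$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of $\overline{M}_{0,r+1}(X,1)$ over $x$ is unobstructed. It maps birationally to the $r$-fold fiber product of $U$ over $M$, which gives (1). In $K(M)$ we have $T_M=R\pi_*\big((e^*T_X-T_\pi)\otimes\OO(-\sigma)\big)$, and $c_1(T_\pi)=2\sigma+\pi^*\psi$. Now (2) follows from the Grothendieck-Riemann-Roch theorem and the identities above.
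\end{proof}

A \emph{covering family} is an irreducible component of the space of lines whose members cover $X$. Its members through $x$ form a union of connected components of $M$, which are permuted transitively by monodromy as $x$ varies. The image of this union under $\tau$ is the \emph{variety of minimal rational tangents} (VMRT) of the family.

\subsection{Main results}
Table \ref{tabS} lists the irreducible compact Hermitian symmetric spaces $S$ other than projective spaces and quadrics, together with the space $M_S$ of lines through a point. (The quadric $Gr(2,4)$ is retained.) In each case $M_S$ is conic-connected, and $\tau$ is the embedding by the complete linear system $|\psi|$. In particular $h^0(M_S,\psi)=N$.

\begin{table}[h]
\caption{}\label{tabS}
\begin{tabular}{|l|c|c|c|}
\hline
$S$ & $N$ & $M_S$ & $\psi$\\ \hline\hline
$Gr(a+1,a+b+2)$, $1\leq a\leq b$ & $(a+1)(b+1)$ & $\PP^a\times\PP^b$ & $\OO(1,1)$\\ \hline
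$LG(n,2n)$, $n\geq3$ & $n(n+1)/2$ & $\PP^{n-1}$ & $\OO(2)$\\ \hline
spinor variety $\mathbb{S}_n$, $n\geq5$ & $n(n-1)/2$ & $Gr(2,n)$ & $\OO(1)$\\ \hline
$E_6/P_1$ & $16$ & $\mathbb{S}_5$ & $\OO(1)$\\ \hline
$E_7/P_7$ & $27$ & $E_6/P_1$ & $\OO(1)$\\ \hline
\end{tabular}
\end{table}

We recall two results on VMRTs. In both, $X$ is as in section \ref{subsecnot}.

\begin{prop}[Mok \cite{Mok}; see also \cite{HH}]\label{propMok}
If the VMRT of a covering family at a general point of $X$ is projectively equivalent to that of $S$, then $X\cong S$.
\end{prop}

\begin{prop}[Hwang-Mok; see section 1 of \cite{HM98} and section 2 of \cite{Hw}]\label{propHM}
Suppose that the VMRT $\mathcal{C}$ of a covering family is irreducible. Let $W\subset T_xX$ be the span of its affine cone $\hat{\mathcal{C}}$. Then $W=T_xX$ in each of the following cases.
\begin{enumerate}
\item The bivectors $v\wedge w$, with $v$ a smooth point of $\hat{\mathcal{C}}$ and $w\in T_v\hat{\mathcal{C}}$, span $\bigwedge^2W$.
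\item $\mathcal{C}$ is smooth and $2\dim\mathcal{C}+2>N$.
\end{enumerate}
\end{prop}

\begin{cor}\label{corconic}
Suppose that the members of a covering family through a general point form a single conic-connected component $M_0$ of $M$. Then $\tau(M_0)$ spans $\PP(T_xX)$. If moreover $\dim X=\dim S$ and $(M_0,\psi)\cong(M_S,\psi)$, then $X\cong S$.
\end{cor}

\begin{proof}
Two general points of the cone over $\tau(M_0)$ are proportional to $v_0$ and $v_2$ for some curve $v(t)=v_0+tv_1+t^2v_2$ in the cone. The coefficient of $t$ in $v(t)\wedge v'(t)$ is $2v_0\wedge v_2$. Hence Proposition \ref{propHM} (1) applies. Under the further hypotheses, $\tau$ is given by the complete system $|\psi|$, and we use Proposition \ref{propMok}.
\end{proof}

We also need the following classification results. By a scroll we mean a projective bundle whose fibers are polarized by $\OO(1)$.

\begin{prop}\label{propclass}
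Let $A$ be an ample line bundle on a connected projective manifold $Y$ of dimension $r$.
\begin{enumerate}
\item \cite{KO} If $-K_Y\equiv(r+1)A$, then $(Y,A)\cong(\PP^r,\OO(1))$. If $-K_Y\equiv rA$, then $(Y,A)$ is a quadric with its hyperplane class.
\item \cite{Wi} If $-K_Y\equiv kA$ for an integer $k\geq r/2+1$, then either $Y$ has Picard number one, or $k=r/2+1$ and $Y\cong\PP^{k-1}\times\PP^{k-1}$.
\item \cite{Fu90,Mu} If $r=6$, $-K_Y\equiv5A$ and $A^6=5$, then $Y\cong Gr(2,5)$. If $r=10$, $-K_Y\equiv8A$ and $h^0(A)\geq16$, then $Y\cong\mathbb{S}_5$.
\item \cite{Fu87} If $r\geq3$ and $K_Y+(r-1)A$ is not nef, then $(Y,A)$ is as in {\upshape(1)} or is a scroll over a smooth curve.
\item \cite{Fu87} A morphism from $Y$ onto a smooth curve with general fiber $(\PP^{r-1},\OO(1))$ is a scroll.
\end{enumerate}
\end{prop}

\begin{defn}
A Fano manifold $X$ is a \textbf{numerical copy} of $S$ if it satisfies condition (3) of Theorem \ref{thmgeneral}. We then identify $H^*(X,\ZZ)$ with $H^*(S,\ZZ)$.
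\end{defn}

For a numerical copy, Lemma \ref{lemtaut} gives the following principle.
\begin{itemize}
\item[$(*)$] {\itshape Every polynomial in the classes $T(\gamma)$ and the Chern classes of the tangent bundle has the same integral over $M$ as over $M_S$.}
\end{itemize}
For instance $\int_M\psi^p>0$, so $M$ is nonempty. The algebraic form of our main result is as follows.

\begin{thm}\label{thmcopy}
Every numerical copy of an irreducible compact Hermitian symmetric space $S$ is isomorphic to $S$.
\end{thm}

\section{Proof of Theorem \ref{thmcopy} for Grassmannians}

We start with two propositions which hold for any $X$ as in section \ref{subsecnot} with $M\neq\emptyset$ and $p\leq N-2$.

Put $V:=T_x^*X$. Each $\alpha\in V$ defines a section $s_\alpha$ of $\psi$. Let $J$ be the bundle of first order jets of $\psi$, which has rank $p+1$. We consider the zero scheme
$$Z:=\{(m,[\alpha])\in M\times\PP(V)\mid \text{the $1$-jet of $s_\alpha$ vanishes at } m\}$$
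of the natural section of $J\boxtimes\OO(1)$. Let $Z_i$ be its irreducible components, $Z_i^\vee\subset\PP(V)$ their images, and $d_i$ the dimension of a general fiber of $Z_i\to Z_i^\vee$. We regard these fibers as subsets of $M$.

\begin{prop}\label{proplinear}
The scheme $Z$ has pure dimension $N-2$. Each irreducible component of a general fiber of $Z_i\to Z_i^\vee$ is mapped by $\tau$ isomorphically onto a linear space of dimension $d_i$.
\end{prop}

If $d_i\geq1$, we let $\ell_i$ be a line in such a component, and put $t_i:=-K_M\cdot\ell_i$. Since $Z_i$ is irreducible, the numerical class of $\ell_i$ depends only on $i$.

\begin{prop}\label{propdegree}
Suppose that $d_i\geq1$ for all $i$. Then for each $i$ there is an index $j$ such that
$$d_j\leq d_i\qquad\text{and}\qquad t_i=t_j=\frac{p+d_j}{2}+1.$$
\end{prop}

Now let $X$ be a numerical copy of $S=Gr(a+1,a+b+2)$, where $1\leq a\leq b$. Then $p=a+b\leq N-2$. We put $\delta:=b-a$.

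The lines in the two factors of $M_S$ sweep out the two kinds of planes in $S$. Hence $T:H^4(S,\ZZ)\to H^2(M_S,\ZZ)$ is an isomorphism. Let $\gamma$ correspond to the hyperplane class of $\PP^a$, and put $D:=T(\gamma)\in H^2(M,\ZZ)$. The Hodge structure $H^4(X)$ has rank two and contains $H\cdot H$, so it is of type $(2,2)$. Thus $D$ is the class of a line bundle, which we also denote by $D$. Computing $\theta_1$ on $S$ and using Lemma \ref{lemtaut} (2), we obtain
\begin{equation}\label{eqK}
K_M\equiv\delta D-(b+1)\psi.
\end{equation}

\begin{prop}\label{propnef}
If $a<b$, then $D$ is nef.
\end{prop}

\begin{prop}\label{propSegre}
If $a<b$, then $X$ has a covering family whose VMRT is the Segre variety $\PP^a\times\PP^b\subset\PP^{N-1}$.
\end{prop}

For $a<b$, the theorem follows from Propositions \ref{propSegre} and \ref{propMok}. For $a=b$, every component of $M$ is Fano by \eqref{eqK}. Since $\chi(\OO_M)=1$ by $(*)$, $M$ is connected. Its Picard number is at least two, because $D^p=0$ and $D^a\psi^b=1$. So $M\cong\PP^a\times\PP^a$ by Proposition \ref{propclass} (2), and $X\cong S$ by Corollary \ref{corconic}. It remains to prove the four propositions.

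\subsection{Proof of Proposition \ref{proplinear}}
By its definition as a zero scheme, $Z$ has no component of dimension less than $N-2$. Let $\Sigma_i$ be the image of $Z_i$ in $M$. For a general $(m,[\alpha])\in Z_i$, the hyperplane $\alpha$ is tangent to $\tau(\Sigma_i)$ at $\tau(m)$. So $\tau\times\mathrm{id}$ maps $Z_i$ finitely into the conormal variety of $\tau(\Sigma_i)$, which is irreducible of dimension $N-2$. Hence $\dim Z_i=N-2$, and $Z_i^\vee$ is the dual variety of $\tau(\Sigma_i)$. The reflexivity theorem now gives the following.
\begin{itemize}
\item[$(**)$] {\itshape For general $[\alpha]\in Z_i^\vee$, each component of the fiber of $Z_i$ over $[\alpha]$ is mapped by $\tau$ finitely onto the projectivized annihilator of the affine tangent space of $Z_i^\vee$ at $\alpha$.}
\end{itemize}
Let $L$ be such a component, and put $d:=d_i$. A finite birational morphism onto $\PP^d$ is an isomorphism, so it suffices to show that $\psi^d\cdot L=1$.

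Let $\mathcal{Q}$ be the variety of pairs $(u,\eta)$, where $u:\PP^1\to X$ is the normalization of a free line and $0\neq\eta\in H^0(u^*\Omega_X)$. Let $\mathcal{U}\to\mathcal{Q}$ be the universal $\PP^1$-bundle. The sections $\eta$ define a morphism $\varepsilon:\mathcal{U}\to T^*X$. We call the images of the fibers \emph{lifted lines}.

Suppose that $u(0)=x$, and let $m\in M$ be the corresponding point. Write $u^*T_X=P\oplus\OO^{q}$ with $P$ ample. Evaluation at $0$ identifies $H^0(u^*\Omega_X)$ with the annihilator of the fiber $P_0$. On the other hand, $P_0$ consists of the derivatives at $0$ of the sections of $u^*T_X$ vanishing at $0$. These are the first order variations of $u'(0)$ under deformations fixing $u(0)$. So $\alpha$ annihilates $P_0$ exactly when $(m,[\alpha])\in Z$. Thus the fiber of $\mathcal{U}\to X$ over $x$ is the natural $\CC^*$-bundle over $Z$.

Since $x$ is general, the part of this bundle over $Z_i$ is a component of a general fiber of $\mathcal{U}'\to X$, for some irreducible component $\mathcal{U}'$ of $\mathcal{U}$ dominating $X$. We have $\dim\mathcal{U}'=2N-1$. The closure $\mathcal{Z}$ of $\varepsilon(\mathcal{U}')$ therefore has codimension $d+1$ in $T^*X$. On a dense open subset $\mathcal{Z}^\circ$, the kernel of the restricted holomorphic symplectic form is a regular foliation of rank at most $d+1$. A holomorphic $2$-form on a $\PP^1$-bundle over a manifold is pulled back from the base. By generic smoothness, the general lifted line of $\mathcal{U}'$ is thus tangent to the foliation. By continuity, every lifted line of $\mathcal{U}'$ is tangent to it inside $\mathcal{Z}^\circ$.

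We may assume that $z:=(x,\alpha)$ lies in $\mathcal{Z}^\circ$. The lifted lines through $z$ parametrized by $L$ give a morphism $g:\pi^{-1}(L)\to T^*X$ lifting $e$. Its image $\Lambda$ has dimension $d+1$, and $g^{-1}(z)=\sigma|_L$ as schemes. Hence the germ of $\Lambda$ at $z$ is the image of a neighborhood of $\sigma|_L$, and it lies in the local leaf through $z$. By dimension it equals this leaf. Thus $\Lambda$ is smooth at $z$.

Let $E$ be the exceptional divisor of the blow-up of $\Lambda$ at $z$. The map $g$ lifts to the blow-up, and $E$ pulls back to $\sigma|_L$. Comparing top self-intersections gives $\psi^d\cdot L=\deg g$. By \eqref{eqH}, the class $H-E$ pulls back to $\pi^*\psi$. It is therefore zero on the strict transform of each of our lifted lines. Since $\psi$ is ample, any curve in $\pi^{-1}(L)$ mapping onto such a transform is a fiber of $\pi$.

Let $w_1,w_2$ be preimages of a general point of $\Lambda$. As $g$ is \'etale at $w_2$, some curve through $w_2$ maps onto the image of the fiber through $w_1$. This curve is a fiber of $\pi$, and it defines the same line in $X$. So $\pi(w_1)=\pi(w_2)$, and then $w_1=w_2$. Hence $\deg g=1$. \qed

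\subsection{Proof of Proposition \ref{propdegree}}
We use two facts about an isolated critical point of a holomorphic function.
\begin{itemize}
\item[(a)] If, under a small deformation, all nearby critical points have the same critical value, then there is only one of them. In particular the Milnor number is unchanged \cite{Le}.
\item[(b)] The Lefschetz number of the monodromy on the Milnor fiber is zero \cite{ACa}.
\end{itemize}

We argue by induction on $d:=d_i$. Let $[\alpha]\in Z_i^\vee$ be general, and let $L\cong\PP^d$ be a component of the fiber of $Z_i$ over it. A component $Z_j$ has a point over $[\alpha]$ only if $Z_j^\vee\supset Z_i^\vee$. Let $Z'$ be the union of the components with $Z_j^\vee=Z_i^\vee$, and $Z''$ the union of those with $Z_j^\vee\supsetneq Z_i^\vee$. The latter have $d_j<d$.

\smallskip
\emph{Case 1: $L\times\{[\alpha]\}$ meets a component $Z_j$ of $Z''$ along a hypersurface.}
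Let $G\subset L$ be an irreducible hypersurface in the intersection. The preimage of $Z_i^\vee$ in $Z_j$ is a proper closed subset, so the fiber $F$ of $Z_j$ over $[\alpha]$ has dimension at most $d-1$. Hence $G$ is an irreducible component of $F$. Lines cannot break under specialization. Thus every point of $Z_j$ lies on a line of class $\ell_j$ contained in a fiber of $Z_j\to Z_j^\vee$. At a general point of $G$, this line is contained in $G\subset L$. So $t_i=t_j$, and the induction hypothesis applies to $Z_j$.

\smallskip
\emph{Case 2: $L\times\{[\alpha]\}$ meets $Z''$ in codimension at least two, or not at all.}
We show that $t_i=(p+d)/2+1$. This is clear if $d=p$, so we assume that $d<p$. Let $L^\circ\subset L$ be the complement of the intersection with $Z''$.

Let $\hat M$ be the complement of the zero section in $\psi^{-1}$, and let $\hat L^\circ\subset\hat L\subset\hat M$ be the preimages of $L^\circ\subset L$. Elements of $V$ give functions on $\hat M$, homogeneous of degree one. Choose $y_0,\dots,y_d\in V$ restricting to homogeneous coordinates on $\tau(L)$. Then
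$$y=(y_0,\dots,y_d):\hat M\to\CC^{d+1}$$
maps $\hat L$ isomorphically onto $\CC^{d+1}\setminus\{0\}$. In particular, $y$ is a submersion near $\hat L$.

Consider a point close to a given point of $\hat L^\circ$, at which $s_\alpha$ is critical along the fiber of $y$. There we have $ds_\alpha=\sum c_k\,dy_k$ with small $c_k$. By homogeneity, its image $m\in M$ satisfies $(m,[\alpha-\sum c_ky_k])\in Z$. Near $L^\circ\times\{[\alpha]\}$ the sets $Z$ and $Z'$ coincide, so $[\alpha-\sum c_ky_k]\in Z_i^\vee$. By $(**)$, the span of the $y_k$ is complementary to the affine tangent space of $Z_i^\vee$ at $\alpha$. Hence all $c_k$ vanish, and $m$ lies in the fiber of $Z'$ over $[\alpha]$.

It follows that all these relative critical points have critical value zero. By $(**)$ again, they are isolated in the fibers of $y$. By (a), the restrictions of $s_\alpha$ to the fibers of $y$ form a family of isolated singularities along $\hat L^\circ$ with constant Milnor number $\mu$. The cohomology groups of their Milnor fibers form a local system on $\hat L^\circ$. This local system is constant, because $\hat L^\circ$ is the complement in $\CC^{d+1}$ of a subset of codimension at least two.

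Scalar multiplication by $\lambda\in\CC^*$ multiplies both $y$ and $s_\alpha$ by $\lambda$. Hence transport around an orbit of the unit circle is the inverse of the Milnor monodromy. This monodromy is therefore trivial on cohomology. By (b), the Euler number $1\pm\mu$ of the Milnor fiber is zero, and so $\mu=1$.

Consequently, the Hessian of $s_\alpha$ is nondegenerate on the normal bundle $\mathcal{N}$ of $L$ in $M$ at every point of $L^\circ$. As in \cite{Ein}, it gives $\mathcal{N}\cong\mathcal{N}^*\otimes\psi$ on $L^\circ$. On a line in $L^\circ$ we get $\deg\mathcal{N}=(p-d)/2$. Hence $t_i=d+1+(p-d)/2$, as required. \qed

\subsection{Proof of Proposition \ref{propnef}}
Let $h$ be the hyperplane class of $\PP(V)$. Since $Z$ has the expected dimension, its fundamental cycle represents $c_{p+1}(J\boxtimes\OO(1))$. Therefore
$$I_{r,s}:=\int_{[Z]}\psi^rD^sh^{N-2-r-s}=\int_M\psi^rD^sc_{p-r-s}(J)\qquad(r+s\leq N-2).$$
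By $(*)$, we may compute these numbers on $S$.

For $S$, the variety $Z$ consists of the triples $([v],[w],[\alpha])$, where $\alpha$ is a bilinear form on $\CC^{a+1}\times\CC^{b+1}$ with $\alpha(v,\cdot)=0$ and $\alpha(\cdot,w)=0$. Such a form has rank at most $a$. So the nonempty fibers of the projection to $\PP^a\times\PP(V)$ have dimension at least $\delta$. Since $D$ and $h$ are pulled back by this projection, we obtain
\begin{equation}\label{eqvanish}
I_{r,s}=0\qquad\text{whenever } r<\delta.
\end{equation}

We return to $X$. Each $Z_i$ makes a nonnegative contribution to $I_{r,0}$, and a positive one if $r=d_i$. Hence $d_i\geq\delta\geq1$ for all $i$, and Proposition \ref{propdegree} applies. Put $k_i:=-D\cdot\ell_i$. By \eqref{eqK} we have $t_i=b+1+\delta k_i$. So for each $i$ there is an index $j$ with
\begin{equation}\label{eqdk}
k_j=k_i\qquad\text{and}\qquad d_i\geq d_j=\delta(1+2k_i).
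\end{equation}
In particular, $k_i\geq0$ and $t_i\geq b+1$.

\begin{lemma}\label{lemcomponent}
Let $M'$ be a connected component of $M$. Some $Z_i$ dominates $M'$, and all $Z_i$ lying over $M'$ have the same $k_i$. If this number is zero, then $D|_{M'}$ is semiample.
\end{lemma}

\begin{proof}
Since $p+1<N$, the map $Z\to M$ is surjective. Choose $Z_i$ dominating $M'$. Then a line of class $\ell_i$ passes through every point of $M'$.

Recall that the deformations of a line $\ell$ through a fixed point of $\ell$ sweep out a variety of dimension at least $-K_M\cdot\ell-1$. All curves on this variety are numerically proportional to $\ell$ (see IV.2.6 and II.4.21 of \cite{Ko96}). Suppose that $\ell\subset M'$ and $-K_M\cdot\ell\geq b+1$. At a point of $\ell$, the classes $\ell$ and $\ell_i$ give two such varieties of dimension at least $b$. They share a curve, because $2b>p$. Hence $\ell\equiv\ell_i$. This proves the first assertion.

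Suppose that $k_i=0$ and that $D|_{M'}$ is not nef. By \eqref{eqK} and the cone theorem, there is a rational curve $C\subset M'$ with
$$(b+1)\,\psi\cdot C<-K_M\cdot C\leq p+1<2(b+1).$$
Then $C$ is a line with $-K_M\cdot C>b+1=t_i$, contrary to what we have just shown. So $D|_{M'}$ is nef. Since $\delta D-K_M$ is ample, $D|_{M'}$ is semiample by the base point free theorem.
\end{proof}

It remains to show that all $k_i$ vanish. Otherwise, let $k$ be the least positive value among them, and put $d:=\delta(1+2k)$. We consider
$$I_{\delta-1,\,2\delta k+1}=\int_{[Z]}\psi^{\delta-1}D^{2\delta k+1}h^{N-2-d}.$$

Suppose first that $k_i=0$. A multiple of $D$ defines a morphism $M'\to B$ on the component $M'$ under $Z_i$, and this morphism contracts the linear spaces of Proposition \ref{proplinear}. So the image of $Z_i$ in $B\times\PP(V)$ has dimension at most $N-2-\delta$. The factors $D$ and $h$ have total degree $N-1-\delta$. Hence $Z_i$ contributes zero.

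Suppose next that $k_i>0$. By \eqref{eqdk} we have $d_i\geq d$. If $d_i>d$, then $h^{N-2-d}$ vanishes on $Z_i$. If $d_i=d$, then $k_i=k$, and $D$ restricts to $-k\psi$ on the linear spaces of Proposition \ref{proplinear}. The contribution of $Z_i$ is then a positive multiple of $(-k)^{2\delta k+1}$, which is negative. This last case does occur, again by \eqref{eqdk}.

Thus $I_{\delta-1,\,2\delta k+1}<0$, contradicting \eqref{eqvanish}. \qed

\subsection{Proof of Proposition \ref{propSegre}}
By Proposition \ref{propnef} and the base point free theorem, each component $M'$ of $M$ has a morphism with connected fibers onto a normal variety $B'$, such that $D$ is the pullback of an ample line bundle. By $(*)$ we have
$$D^{a+1}\psi^{b-1}=0,\qquad D^a\psi^b=1,\qquad D^{a-1}\psi^{b+1}=b+1.$$
So every $B'$ has dimension at most $a$, with equality for exactly one component. We denote the corresponding morphism by $f:M_0\to B$, and write $D=f^*A$. Then $A^a=1$. Monodromy preserves $D$ and $\psi$, so it preserves $M_0$. Hence $M_0$ consists of all members through $x$ of one covering family.

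By \eqref{eqK} and Proposition \ref{propclass} (1), the general fiber of $f$ is $(\PP^b,\OO(1))$. Likewise, if $\dim B'=a-1$, then the general fiber of $M'\to B'$ is a quadric of dimension $b+1$.

\begin{lemma}\label{lembase}
We have $(B,A)\cong(\PP^a,\OO(1))$. For a general line $\lambda\subset B$, we have $(f^{-1}(\lambda),\psi)\cong(\PP^1\times\PP^b,\OO(1,1))$.
\end{lemma}

\begin{proof}
Take $u\gg0$, and let $Y\subset M$ be the intersection of $a-1$ general members of $|uD|$. By Proposition \ref{propclass} (5), $Y$ is the disjoint union of a $\PP^b$-bundle over a smooth curve $C\subset B$ and some quadrics of dimension $b+1$. A quadric occurs exactly when some $B'$ has dimension $a-1$.

By $(*)$, $Y$ has the same Chern numbers as $C_S\times\PP^b$, where $C_S\subset\PP^a$ is a smooth intersection of $a-1$ hypersurfaces of degree $u$. The number
$$\chi_{\mathrm{top}}-2(b+1)\chi(\OO)$$
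vanishes for every $\PP^b$-bundle over a curve. For our quadrics it is at most $(b+3)-2(b+1)$, which is negative as $b\geq2$. Hence no quadric occurs, and $C$ has the same genus as $C_S$.

By adjunction, $K_B\cdot A^{a-1}=-(a+1)$. On a resolution $\tilde B$ of $B$ we thus have $H^0(K_{\tilde B}+tA)=0$ for $1\leq t\leq a$. By Theorem 2.2 of \cite{Fu89}, a nef and big line bundle with this property is the pullback of $\OO(1)$ under a birational morphism to $\PP^a$. Since $A$ is ample on the normal variety $B$, the first assertion follows.

Finally, $f^{-1}(\lambda)$ is a scroll by Proposition \ref{propclass} (5). Only $M_0$ contributes to $D^{a-1}\psi^{b+1}$, so this scroll comes from an ample bundle on $\PP^1$ of rank $b+1$ and degree $b+1$. Such a bundle is $\OO(1)^{b+1}$.
\end{proof}

By the lemma, $M_0$ is conic-connected. So $V\to H^0(M_0,\psi)$ is injective, by Corollary \ref{corconic}.

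Put $\mathcal{W}:=f_*\psi\otimes\OO(-1)$. This is a torsion free sheaf on $\PP^a$, and it is trivial of rank $b+1$ on a general line. Let $\mathcal{W}_r$ be its restriction to the member $\PP^r$ of a general flag of linear subspaces. We have $H^0(\mathcal{W}_r(-1))=0$ for $r\geq1$. Hence each $H^0(\mathcal{W}_r)$ injects into $H^0(\mathcal{W}_1)=\CC^{b+1}$. The restriction sequences give
$$N\leq h^0(M_0,\psi)=h^0(\mathcal{W}(1))\leq2(b+1)+\sum_{r=2}^ah^0(\mathcal{W}_r)\leq(a+1)(b+1)=N.$$
Thus $h^0(\mathcal{W})=b+1$, and the global sections trivialize $\mathcal{W}$ near a general line. It follows that
$$V=H^0(M_0,\psi)=H^0(\PP^a,\OO(1))\otimes H^0(\mathcal{W}).$$
Over a dense open subset $B^\circ\subset\PP^a$, the map $\tau$ is therefore the Segre embedding of $B^\circ\times\PP^b$. So $\tau(M_0)$ is the Segre variety. \qed

\section{Conclusions for general $S$}

For projective spaces and quadrics, Theorem \ref{thmcopy} is Proposition \ref{propclass} (1). By Corollary \ref{corconic}, the next proposition settles all the remaining cases.

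\begin{prop}\label{proprest}
Let $S$ be one of the spaces in the last four rows of Table \ref{tabS}, and let $X$ be a numerical copy of $S$. Then $(M,\psi)\cong(M_S,\psi)$.
\end{prop}

\begin{proof}
Here $H^4(S)$ has rank one. By Lemma \ref{lemtaut} (2), $-K_M$ is numerically the same positive multiple of $\psi$ as $-K_{M_S}$. Since $\chi(\OO_M)=1$, it follows that $M$ is a connected Fano manifold. It suffices to show that $M\cong M_S$, since $\psi$ is then determined by $K_M$.

For $S=LG(n,2n)$, the class $H\cdot H$ is divisible by two in $H^4(S,\ZZ)$. So $\psi=2A$ and $-K_M\equiv nA$ for a line bundle $A$. Hence $M\cong\PP^{n-1}$ by Proposition \ref{propclass} (1).

For $S=\mathbb{S}_5$, we have $\dim M=6$, $-K_M\equiv5\psi$ and $\psi^6=5$. For $S=E_6/P_1$, we have $\dim M=10$, $-K_M\equiv8\psi$ and $h^0(\psi)=\chi(\psi)=16$. Proposition \ref{propclass} (3) applies in both cases.

We are left with $S=E_7/P_7$, and with $S=\mathbb{S}_{m+2}$ for $m\geq4$. Write $-K_M\equiv\iota\psi$. The pair $(\dim M,\iota)$ equals $(16,12)$ and $(2m,m+2)$ respectively. So $\iota>\frac12\dim M+1$, and $M$ has Picard number one by Proposition \ref{propclass} (2). By Mori's theorem, $M$ is covered by rational curves of anticanonical degree at most $\dim M+1$. These curves must be lines.

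We may therefore apply section \ref{subsecnot} to $(M,\psi)$ at a general point $z\in M$. We denote the resulting objects by $M_2$, $\psi_2$, $\tau_2$ and $T_2$. The dimension of $M_2$ is $10$ and $m$ respectively.

We claim that $\tau_2$ embeds $M_2$ in $\PP(T_zM)$ as a connected, linearly nondegenerate submanifold. The finite map $\tau$ is an immersion at $z$, and it maps each line $\ell$ of $M$ isomorphically onto a line of $\PP(T_xX)$. So a line through $z$ is determined by its tangent direction, and $\tau_2$ is injective. Moreover $T_M|_\ell$ is a subsheaf of $\OO(2)\oplus\OO(1)^{N-2}$ for such a line. Thus a section of $T_M|_\ell$ vanishing twice at $z$ is tangent to $\ell$, which means that $\tau_2$ is an immersion. Since $2\dim M_2\geq\dim M-1$, any two components of the image meet. Hence $M_2$ is connected. It is nondegenerate by Proposition \ref{propHM} (2).

Applying Lemma \ref{lemtaut} (2) twice, we find that
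\begin{equation}\label{eqsecond}
c_1(M_2)=T_2T(\theta)\qquad\text{and}\qquad\psi_2=T_2T(H^3),
\end{equation}
where $\theta\in H^6(S,\QQ)$ is the same class for $X$ as for $S$.

Let $S=E_7/P_7$. Then $H^6(S)$ has rank one, and for $S$ itself we have $M_2=\mathbb{S}_5$. So \eqref{eqsecond} gives $-K_{M_2}\equiv8\psi_2$. By nondegeneracy, $h^0(\psi_2)\geq16$. Hence $M_2\cong\mathbb{S}_5$ by Proposition \ref{propclass} (3). Corollary \ref{corconic}, applied to $M$, gives $M\cong E_6/P_1$.

The case $S=\mathbb{S}_{m+2}$ is completed in section \ref{secapp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgeneral}]
The K\"ahler forms on $S$ form a convex set, so (1) implies (2). Theorem \ref{thmcopy} says that (3) implies (1).

Assume (2), and identify the underlying manifolds by the given diffeomorphism. The classes of the symplectic forms along the path are nonzero elements of $H^2(S,\mathbb{R})=\mathbb{R}H$. So the K\"ahler class of $X$ is a positive multiple of $H$. Thus $X$ is projective and $H$ is ample. Chern classes are constant along the path, and hence $X$ is Fano. Gromov-Witten invariants are also constant along the path, and they agree with the algebraic ones \cite{LT}. This proves (3).
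\end{proof}

\section{Appendix}\label{secapp}

\subsection{Proof of Proposition \ref{proprest} (Continued)}
Let $S=\mathbb{S}_{m+2}$ with $m\geq4$. We have shown that $M_2\subset\PP^{2m-1}$ is a connected, nondegenerate submanifold of dimension $m$. By Proposition \ref{propMok}, applied to $M$, it suffices to show that $M_2$ is the Segre variety $\PP^1\times\PP^{m-1}$.

Let $\gamma\in H^6(S,\ZZ)$ be the special Schubert class. It is the class of the maximal isotropic subspaces that meet a fixed isotropic subspace of dimension $m-1$. The classes $\gamma$ and $H^3$ form a basis of $H^6(S,\QQ)$. For $S$ itself, $T(\gamma)$ is the class of the $2$-planes meeting a fixed subspace of dimension $m-1$ in $\CC^{m+2}$. Hence $T_2T(\gamma)$ is the hyperplane class of the second factor of $\PP^1\times\PP^{m-1}$. This shows that $\theta=2H^3+(m-2)\gamma$ in \eqref{eqsecond}. For $X$ we obtain
\begin{equation}\label{eqspinor}
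-K_{M_2}\equiv2\psi_2+(m-2)G,\qquad\text{where } G:=T_2T(\gamma)\in H^2(M_2,\ZZ).
\end{equation}

\begin{lemma}
The class $K_{M_2}+2\psi_2$ is not nef.
\end{lemma}

\begin{proof}
For a projective subvariety $Y$, let $\mathfrak{a}(Y)$ be the Lie algebra of vector fields on the ambient projective space that are tangent to $Y$. We use the following result on prolongations, due to Hwang-Mok \cite{HM05} and Fu-Hwang \cite{FH}. Suppose that the VMRT $\mathcal{C}$ at a general point of a Fano manifold $F$ is smooth, irreducible and nondegenerate, but not conic-connected. Then the Lie algebra of linear automorphisms of $\hat{\mathcal{C}}$ has zero prolongation, and consequently
$$h^0(F,T_F)\leq\dim F+1+\dim\mathfrak{a}(\mathcal{C}).$$

Suppose that $K_{M_2}+2\psi_2$ is nef. A rational curve of degree at most two through two general points of $M_2$ would be very free. Its anticanonical degree would be at least $m+1>4$. Hence $M_2$ is not conic-connected.

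We bound $\mathfrak{a}(M_2)$ by taking hyperplane sections, as in \cite{FOX}. Let $Y\subsetneq\PP^r$ be smooth, connected and nondegenerate, of dimension at least two. Let $\Pi$ be a general hyperplane. The elements of $\mathfrak{a}(Y)$ tangent to $\Pi$ form a subspace of codimension at most $r$. This subspace injects into $\mathfrak{a}(Y\cap\Pi)$. Indeed, a nonzero vector field vanishing on $\Pi$ moves points along the lines through one fixed point, and $Y$ is not a cone. Thus
$$\dim\mathfrak{a}(Y)\leq r+\dim\mathfrak{a}(Y\cap\Pi).$$
A general linear section of $M_2$ of codimension two has nef canonical class. It is not uniruled, so no connected linear algebraic group acts nontrivially on it. Therefore $\dim\mathfrak{a}(M_2)\leq(2m-1)+(2m-2)$, and $h^0(M,T_M)\leq6m-2$.

On the other hand, $M$ is Fano, so $H^i(M,T_M)=0$ for $i\geq2$ by Akizuki-Nakano vanishing. By $(*)$,
$$h^0(M,T_M)\geq\chi(M,T_M)=\chi(M_S,T_{M_S})=(m+2)^2-1>6m-2.$$
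This is a contradiction.
\end{proof}

By the lemma, \eqref{eqspinor} and the cone theorem, there is a rational curve $C\subset M_2$ with
$$G\cdot C\geq1\qquad\text{and}\qquad2\,\psi_2\cdot C+(m-2)\,G\cdot C\leq m+1.$$
Hence $\psi_2\cdot C=1$ and $-K_{M_2}\cdot C\geq m$. So $K_{M_2}+(m-1)\psi_2$ is not nef. A linear space or a quadric of dimension $m$ does not span $\PP^{2m-1}$. By Proposition \ref{propclass} (4), $M_2$ is therefore a scroll $f:M_2\to\Gamma$ over a smooth curve.

Fix a point $o\in\Gamma$. The fiber $f^{-1}(o)$ is a linear subspace of $\PP^{2m-1}$, cut out by $m$ linear forms. These forms generate $\psi_2\otimes f^*\OO_\Gamma(-o)$, so they give a basis of its sections on every fiber. Thus $f_*\psi_2\cong\OO_\Gamma(o)^m$. Since $\psi_2$ is very ample, so is $\OO_\Gamma(o)$, and $\Gamma\cong\PP^1$. Hence $(M_2,\psi_2)\cong(\PP^1\times\PP^{m-1},\OO(1,1))$. Being nondegenerate in $\PP^{2m-1}$, it is the Segre variety. \qed

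\end{document}
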